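\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bg}{\bar g}
\newcommand{\Sl}{\mathcal S}
\newcommand{\Co}{\mathcal C}
\newcommand{\En}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\U}{\mathcal U}
\newcommand{\Lie}{\mathcal L}
\newcommand{\A}{\mathscr A}
\newcommand{\W}{\mathscr W}
\newcommand{\eps}{\epsilon}
\newcommand{\tom}{\tilde\omega}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\title{Parametrization of all ancient Ricci flows\\ with a smooth compact tangent shrinker}
\author{Claude}
\date{Autonomous unpublished manuscript}
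\begin{document}
\maketitle

\begin{abstract}
We parametrize all ancient Ricci flows with a given smooth compact tangent shrinker at backward infinity. The space of marked solutions is homeomorphic to the product of a vector space and the unstable set of a finite-dimensional gradient flow, compatibly with isometries, parabolic rescaling, and time translation. One Taylor polynomial of the reduced field, of an order depending only on the shrinker, already parametrizes all slow solutions. This removes both the principal hypothesis and the restriction to bounded local families from a theorem of Yu Li. For the Fubini--Study metric in every complex dimension at least two, the nontrivial ancient flows form a closed simplex.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection*{Background and motivation}
Blow-up limits of Ricci flows are ancient solutions, and a noncollapsed ancient solution has in turn a shrinker as its tangent flow at backward infinity \cite{Perelman,Bamler}. One would like to list the ancient solutions that share a tangent flow. We do so when the tangent flow comes from a closed connected shrinker $(M,\bg,\bar f)$, normalized by $\Ric_{\bg}+\nabla^2\bar f=\frac12\bg$.

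Kr\"oncke \cite{Kr} obtained a nontrivial ancient flow from every compact shrinker that is not a local maximum of the entropy. Chan--Ma--Zhang \cite{CMZ} proved that a smooth compact tangent flow is unique. Choi--Lai \cite{CL} classified the exponentially convergent flows, and thereby all ancient flows when the shrinker is integrable; see Choi--Mantoulidis \cite{CM} for gradient flows of elliptic functionals. Without integrability there can also be slow solutions. Their study in analytic variational problems goes back to Adams--Simon \cite{AS}, and Choi--Hung \cite{CH} determined their leading terms.

Our starting point is the work of Yu Li \cite{Li}. He writes the normalized flow, in the time $s=-\log(-t)$, as $\bg+h(s)$ with
\begin{equation}\label{smrf}
 h_s=\V(h),\qquad h\in\Sl=\ker\operatorname{div}_{\bar f},\qquad D\V(0)=L=\Delta_{\bar f}+2\operatorname{Rm}_{\bg}.
\end{equation}
Let $\A$ be the space of germs at $s=-\infty$ of solutions tending smoothly to zero. Then $\A/G$, where $G=\operatorname{Isom}(M,\bg)$, is the set of ancient Ricci flows with the given tangent flow, modulo diffeomorphisms. Let $K$ be the kernel of $L|_{\Sl}$, let $E_+$ be the sum of its positive eigenspaces, and let $\lambda_+$ be its least positive eigenvalue.

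Li constructs polynomial reduced fields $F^{[N]}=F_2+\dots+F_N$ on $K$. He shows that every solution which does not decay exponentially satisfies
\begin{equation}\label{rate}
 \Pi_Kh(s)=|s|^{-1/(\ell_*-2)}(a_*+o(1)),\qquad a_*\ne0,\quad \ell_*\ge r+1,
\end{equation}
where $F_r$ is the first nonzero coefficient. Such a solution is called \emph{slow}, and \emph{principal} if $\ell_*=r+1$. His main result \cite[Theorem 1.4]{Li} parametrizes each bounded local family of principal solutions by trajectories of $F^{[N]}$ and a parameter of dimension $\dim E_+$. The order $N$ is chosen for the family. He also constructs a nonprincipal solution on $\CP^{2n+1}$, to which that theorem does not apply.

\subsection*{Parametrization of all ancient solutions}
Parabolic rescaling by $e^c$ acts on $\A$ by $S_ch=h(\cdot+c)$. Translation $g(t)\mapsto g(t+\theta)$ of the Ricci-flow time lifts to an action $T_\theta$ on $\A$ (Lemma~\ref{translation}). Spaces of germs carry the topology of uniform convergence on half-lines. We write $\En$ for the reduced entropy, an analytic function near $0\in K$. Section~\ref{sec:slice} gives the definitions.

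\begin{theorem}[Global parametrization]\label{main}
For every $k\ge4$ there are $G$-equivariant $C^k$ maps $\Psi:K\to\Sl$ and $F:K\to K$, defined near zero, with the following properties.
\begin{enumerate}
\item For $N<k$, the Taylor polynomial of $F$ of degree $N$ is $F^{[N]}$. After an equivariant $C^{k-1}$ change of coordinates, $F$ is the gradient of $\En$ for an invariant $C^{k-2}$ Riemannian metric.
\item Let $\W$ be the space of germs of solutions of $\beta_s=F(\beta)$ that tend to zero as $s\to-\infty$. There is a $G$-equivariant homeomorphism
\[
 \Theta=(\beta,\zeta):\A\longrightarrow\W\times E_+ .
\]
Its first component is characterized by $\|h(s)-\Psi(\beta(s))\|_{C^j}=O(e^{\gamma s})$ for all $j$ and all $0<\gamma<\lambda_+$.
\item If $\Theta(h)=(\beta,\zeta)$, then for all $c,\theta\in\R$,
\[
 \Theta(S_ch)=(\beta(\cdot+c),e^{cL}\zeta),\qquad \Theta(T_\theta h)=(\beta,\zeta-2\theta\Ric_{\bg}).
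\]
\end{enumerate}
\end{theorem}

The fibre $\beta=0$ consists of the exponentially convergent solutions. The theorem also gives the topology of the moduli space. Let $\mathscr M$ be the space of ancient flows with the given tangent flow, other than the shrinking soliton itself, modulo diffeomorphisms, rescaling, and time translation. Put $E_0=E_+\cap\Ric_{\bg}^\perp$.

\begin{corollary}[The moduli space]\label{moduli}
The space $\mathscr M$ is compact and metrizable. For small $\delta>0$, its \v Cech cohomology is that of
\[
 \{(b,w)\in K\oplus E_0:\ |b|^2+|w|^2=\delta^2,\ \En(b)+\tfrac12\langle Lw,w\rangle>0\}/G .
\]
Slow solutions exist if and only if $0$ is not a local maximum of $\En$.
\end{corollary}

The proof of Theorem~\ref{main} uses a center manifold \cite{VI,HI}, and the product structure is in the spirit of the classical reduction principle for ordinary differential equations \cite{Palmer}. Corollary~\ref{moduli} adapts a theorem of Nowel--Szafraniec \cite{NS} on analytic gradient fields.

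\subsection*{Finite-order parametrization of slow solutions}
The field $F$ depends on a cutoff, whereas $F^{[N]}$ is computed from the shrinker by solving finitely many linear elliptic equations. The next theorem shows that a single $F^{[N]}$ suffices. Call two nowhere zero curves $\beta,\tilde\beta$ in $K$ \emph{$q$-close} if $|\tilde\beta-\beta|=o(|\beta|^q)$ as $s\to-\infty$.

\begin{theorem}[Finite-order parametrization]\label{finite}
There is an integer $\ell$, depending only on the shrinker, such that the following holds for all integers $q\ge\ell$ and $N\ge q+\ell$. Let $\W_N$ be the set of nonzero germs of trajectories $\beta_N$ of $F^{[N]}$ with $\beta_N\to0$ and $\int_{-\infty}|\beta_N|^\ell\,ds<\infty$, and take $k\ge N+3$.
\begin{enumerate}
\item For every slow solution $h$, the curve $\Pi_Kh$ is $q$-close to an element of $\W_N$. Every element of $\W_N$ arises in this way.
\item For each $\beta_N\in\W_N$ there is $m\ge0$ such that the trajectories of $F^{[N]}$ that are $q$-close to $\beta_N$, and the trajectories of $F$ that are $q$-close to $\beta_N$, both form an open $m$-cell. Hence there is a bijection $h\mapsto(\beta_N,\zeta)$ from the set of all slow solutions onto $\W_N\times E_+$, with $\beta_N$ $q$-close to $\Pi_Kh$.
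\item If $q$ exceeds a constant depending only on the shrinker, then $m=0$ for all principal solutions.
\end{enumerate}
\end{theorem}

If the shrinker has finite obstruction order $k_{\rm LZ}$ in the sense of \cite[Section 5.3]{Li}, one can take $\ell=k_{\rm LZ}$, so $N=2k_{\rm LZ}$ is enough for (1) and (2). Part (3) gives Li's parametrization globally and with one order. When $m>0$, the matching inside corresponding cells involves a choice, and we do not assert that the bijection in (2) is continuous. Theorem~\ref{cp} shows that the cells cannot be removed by increasing $q$ and $N$.

The difficulty in the nonprincipal case is that $DF(\beta(s))$ can be much larger than $1/|s|$. Truncation errors can be corrected only if its large eigenvalues do not keep changing sign. This is a question of the type of Thom's non-oscillation conjecture, proofs of which have just appeared for exact trajectories of analytic and definable gradients \cite{NO1,NO2}. Here $F$ is only finitely differentiable and $F^{[N]}$ is only approximately a gradient. We therefore prove a version that tolerates errors (Theorem~\ref{tame}), without using those papers. A graph with normal displacement small compared with the distance to all lower-dimensional sets is also used in \cite{NO1}. The bounded control functions in the proof descend from Kurdyka--Mostowski--Parusi\'nski \cite{KMP} and D'Acunto--Kurdyka \cite{DK}.

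\subsection*{Complex projective examples}
Li found local models of $\mathscr M$ for $\CP^{2n}$ and showed that $\mathscr M$ is a point for $\CP^2$ \cite[Theorem 1.5]{Li}. We determine the whole space in every dimension.

\begin{theorem}[Projective classification]\label{cp}
Let the shrinker be $(\CP^{d-1},g_{\rm FS})$, $d\ge3$. Then $\A$ modulo time translation is homeomorphic to
\[
 \{P\text{ Hermitian }d\times d:\ P\ge0,\ \operatorname{rank}P\le d/2\},
\]
with $PU(d)$ acting by conjugation and $S_c$ by $P\mapsto e^cP$. Consequently $\mathscr M$ is a closed simplex of dimension $\lfloor d/2\rfloor-1$.

A slow solution is nonprincipal exactly when $\operatorname{rank}P=d/2$. In this case put $d=2n+2$, and let $h_0$ correspond to the orthogonal projection onto the range of $P$. If $P$ is not a multiple of this projection, then for some $c$,
\begin{equation}\label{stretched}
 \|h(s)-h_0(s+c)\|_{C^3}=\exp\bigl(-(\sigma_n+o(1))\sqrt{|s|}\bigr),\qquad \sigma_n=\sqrt{\frac{2(2n+5)}{n(n+2)}} .
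\end{equation}
\end{theorem}

Thus on $\CP^{2n+1}$ the nonprincipal flows are open and dense in $\mathscr M$. They form an $n$-parameter family of inequivalent flows that agree to every polynomial order.

\subsection*{Organization of the paper}
Section~\ref{sec:slice} lists the results taken from \cite{Li}. Section~\ref{sec:red} constructs the exact reduced flow, and Section~\ref{sec:global} proves Theorem~\ref{main} and Corollary~\ref{moduli}. Section~\ref{sec:tame} treats approximate gradient trajectories; it is used only for Theorem~\ref{finite}, in Section~\ref{sec:finite}. Section~\ref{sec:cp} proves Theorem~\ref{cp}.

\section{The weighted slice and ancient germs}\label{sec:slice}
Orthogonality refers to the weighted $L^2$ pairing of $(\bg,\bar f)$. Write $\Sl=E_+\oplus K\oplus E_-$, $\Co=E_+\oplus E_-$, and $\|\cdot\|_j$ for the $C^{j,1/2}$ norm. A subscript $j$ on $\Sl$ or $\Co$ indicates this regularity. Let $\mathfrak k$ be the space of Killing fields of $\bg$. For $g=\bg+h$ let $f_g$ be the minimizer for Perelman's $\mu(g,1)$, and put
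\[
 \Phi(g)=\tfrac12g-\Ric_g-\nabla^2f_g,\qquad e(h)=2\bigl(\mu(g,1)-\mu(\bg,1)\bigr).
\]
In the weighted pairing $\langle\cdot,\cdot\rangle_g$ of $(g,f_g)$ we have $De(h)u=2\langle\Phi(g),u\rangle_g$, and $\Phi(g)$ is orthogonal to every $\Lie_Xg$. We use the following facts from \cite{Li}.

\begin{enumerate}
\item[(L1)] (Proposition 2.2.) $\V(h)=2\Phi(g)+\Lie_{Y(h)}g$ with $Y(h)\perp\mathfrak k$. The map $\V:\Sl_3\to\Sl_1$ is analytic near zero and equivariant. We put $\U=\V-L$. Also $\Ric_{\bg}\in\Sl$ and $L\Ric_{\bg}=\Ric_{\bg}$.
\item[(L2)] (Lemma 2.3.) A solution in $C(\Sl_3)\cap C^1(\Sl_1)$ that is small in $\|\cdot\|_3$ on $[s-2,s]$ is smooth on $[s-1,s]$, with uniform bounds of every order.
\item[(L3)] (Appendix A and Theorem 3.4.) If $u$ is continuous in $L^2$ and $u_s=Lu+R$ with $R\in C([s-2,s];\Sl_1)$, then $u\in C(\Sl_3)\cap C^1(\Sl_1)$ on $[s-1,s]$, and there $\|u\|_3\le C\sup_{[s-2,s]}(\|u\|_{L^2}+\|R\|_1)$.
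\item[(L4)] (Section 2.4.) A \emph{gauge} for a Ricci flow $g_{\rm RF}$ is a family of diffeomorphisms $\phi_s$ with $e^s\phi_s^*g_{\rm RF}(-e^{-s})=\bg+h(s)$ for some $h\in\A$, and with pulled-back velocity $Y(h)-\nabla f_{\bg+h}$. Every flow with the given tangent flow has a gauge, every $h\in\A$ occurs, and two gauges of one flow differ by a constant element of $G$.
\item[(L5)] (Section 4.1 and Lemma 5.1.) There is an analytic equivariant graph $h_b=b+W(b)$, with $W(b)\in\Co_3$ of order $|b|^2$, on which $\Pi_\Sl\Phi\in K$. The reduced entropy $\En(b)=e(h_b)$ satisfies $\nabla\En(b)=Q(b)\Pi_\Sl\Phi(\bg+h_b)$, where $Q$ is analytic and $Q(0)=2I$. Moreover $F_r$ is the gradient of the homogeneous term $\En_{r+1}$.
\item[(L6)] (Section 5.2.) Slow solutions satisfy \eqref{rate}, with $F_r(a_*)=a_*/(r-1)$ in the principal case and $F_r(a_*)=0$ otherwise.
\end{enumerate}

We give $\A$ the finest topology for which, for every $s_*$, taking the germ is continuous on the solutions defined on $(-\infty,s_*]$, with the norm $\sup\|h(s)\|_3$. The topology of $\W$ is defined in the same way.

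\begin{lemma}\label{linear}
\textup{(a)} Let $0<\gamma<\lambda_+$ and $\|u\|_{j,\gamma}=\sup_{s\le0}e^{-\gamma s}\|u(s)\|_j$. For $z\in E_+$ and continuous $R$ with $\|R\|_{1,\gamma}<\infty$, the problem $u_s=Lu+R$, $\Pi_+u(0)=z$ has a unique solution with $\|u\|_{3,\gamma}<\infty$, and $\|u\|_{3,\gamma}\le C(|z|+\|R\|_{1,\gamma})$. For paths in $\Co$ this also holds with $\gamma=0$.

\textup{(b)} For paths $\R\to\Co$ and small $\eta\ge0$, the equation $u_s=Lu+R$ with $\|R\|_1\le e^{\eta|s|}$ has a unique solution with $\|u\|_3=O(e^{\eta|s|})$, and the bound is uniform in $\eta$.
\end{lemma}
\begin{proof}
Use variation of constants, integrating the components in $K\oplus E_-$ from $-\infty$. Integrate the component in $E_+$ from $0$ in (a) and from $+\infty$ in (b). The spectral theorem gives the weighted $L^2$ bounds and uniqueness. Then apply (L3).
\end{proof}

\section{The exact reduced flow}\label{sec:red}
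We replace the approximate invariant graphs of \cite{Li} by an exactly invariant one and identify the flow on it.

\subsection{The invariant graph}
We apply the center manifold theorem of Vanderbauwhede--Iooss \cite{VI}; see also \cite[Chapter 2]{HI}. It requires that $\U:\Sl_3\to\Sl_1$ be $C^k$ with $\U(0)=0$ and $D\U(0)=0$, that $K$ be finite-dimensional with an $L$-invariant complement, and that Lemma~\ref{linear}(b) hold on this complement. It gives a $C^k$ map $\Psi:K\to\Sl_3$ near zero with $\Pi_K\Psi(b)=b$, $\Psi(b)=b+O(|b|^2)$, and
\begin{equation}\label{inv}
 \V(\Psi(b))=D\Psi(b)F(b),\qquad F:=\Pi_K\V\circ\Psi .
\end{equation}
The map is obtained as a unique fixed point after $\U$ is multiplied by a cutoff function of $|\Pi_Kh|$, so it is $G$-equivariant. The field $F^{[N]}$ is characterized by the validity of \eqref{inv} modulo $O(|b|^{N+1})$ \cite[Theorem 4.2]{Li}. It is therefore the Taylor polynomial of $F$.

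\subsection{Gradient structure}
\begin{proposition}\label{gradient}
The field $F$ is the gradient of $\En_c=e\circ\Psi$ for an invariant $C^{k-1}$ metric $\mathfrak g$. There is an equivariant $C^{k-1}$ diffeomorphism $\chi$ near zero with $\En_c=\En\circ\chi$.
\end{proposition}
\begin{proof}
For $u\in C^{1,1/2}$ let $\pi_hu=u-\Lie_Xg$, where $X\perp\mathfrak k$ is determined by $\langle\pi_hu,\Lie_{X'}g\rangle_g=0$ for all $X'\perp\mathfrak k$. This elliptic equation for $X$ depends analytically on $h$ and is invertible at $h=0$. So $\pi_h$ is analytic in $h\in\Sl_3$, and $\pi_0=\Pi_\Sl$. By (L1), $\pi_h\V(h)=2\Phi(g)$. Hence
\begin{equation}\label{De}
 De(h)u=\mathfrak m_h(\V(h),u),\qquad \mathfrak m_h(u,v):=\langle\pi_hu,\pi_hv\rangle_g .
\end{equation}
With \eqref{inv}, this proves the first claim for $\mathfrak g=\Psi^*\mathfrak m$.

The operator $\Pi_\Sl\pi_h$ is invertible on $\Sl_1$ and sends $\V(h)$ to $2\Pi_\Sl\Phi(g)$. By (L5), $\V(h_b)=J(b)\nabla\En(b)$, where $J$ is analytic and $J(0)$ is the inclusion of $K$. Put $v=\Psi(b)-h_b\in\Co_3$. Then \eqref{inv} reads
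\[
 D\Psi(b)F(b)-\Bigl(\int_0^1D\V(h_b+tv)\,dt\Bigr)v=J(b)\nabla\En(b).
\]
Regard this as a linear system for $(F,v)\in K\times\Co_3$ with $C^{k-1}$ coefficients. At $b=0$ its left side is $F-Lv$, which is invertible. Thus $v=M_0(b)\nabla\En(b)$ with $M_0\in C^{k-1}$ and $M_0(0)=0$. Taylor's formula for $e$ at $h_b$, together with \eqref{De}, gives
\[
 \En_c=\En+\langle M_1\nabla\En,\nabla\En\rangle,\qquad M_1\in C^{k-1},\quad M_1(0)=0 .
\]
We finish with Tougeron's argument \cite{To}. Write $\En(b+y)=\En(b)+\langle\nabla\En(b),y\rangle+\langle H(b,y)y,y\rangle$, using the integral remainder. The implicit function theorem solves $B+B^*H(b,B\nabla\En)B=M_1$ for a $C^{k-1}$ endomorphism $B(b)$ with $B(0)=0$. Then $\chi(b)=b+B(b)\nabla\En(b)$ satisfies $\En\circ\chi=\En_c$. Every step is equivariant.
\end{proof}

This proves Theorem~\ref{main}(1). The \L ojasiewicz inequality for $\En$ now gives $|\En_c|^\vartheta\le C|F|$ near zero, for some $\vartheta\in(\frac12,1)$ depending only on $\En$. We restrict $F$ to this neighborhood. Along a trajectory, $(\En_c)_s\asymp|F|^2$. Integrating along a nonzero element of $\W$ gives
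\begin{equation}\label{loj}
 \En_c>0,\qquad |\beta|\le C\En_c^{1-\vartheta},\qquad (\En_c)_s\ge C^{-1}\En_c^{2\vartheta}.
\end{equation}
For small $\eps$, let $\W^\eps$ consist of the elements of $\W$ that are defined on $(-\infty,0]$ and have $\En_c(\beta(0))\le\eps$. By \eqref{loj},
\begin{equation}\label{decay}
 |\beta(s)|\le C\min\{\eps^{1-\vartheta},|s|^{-\alpha}\}\quad\text{on }\W^\eps,\qquad \alpha=\frac{1-\vartheta}{2\vartheta-1}.
\end{equation}
So $\W^\eps$ is compact in the uniform norm. Again by \eqref{loj}, each nonzero trajectory in $\W$ reaches the level $\En_c=\eps$ exactly once.

\section{Parametrization of all ancient solutions}\label{sec:global}
We first construct a chart of $\A$ at zero, and then extend it by the two time symmetries.

\subsection{Approximation by exact reduced trajectories}
Fix $0<\gamma<\lambda_+$.

\begin{lemma}\label{track}
If $h\in\A$ is defined on $(-\infty,0]$ and $\delta=\sup\|h\|_3$ is small, there is $\beta\in\W$, defined on $(-\infty,0]$, with $\|h-\Psi(\beta)\|_{3,\gamma}\le C\delta$. Two elements of $\W$ whose difference decays exponentially are equal.
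\end{lemma}
\begin{proof}
Put $b=\Pi_Kh$ and $v=h-\Psi(b)\in\Co$. By \eqref{inv},
\[
 v_s=(I-D\Psi(b)\Pi_K)\bigl(\V(h)-\V(\Psi(b))\bigr)=Lv+A(s)v,\qquad \|A(s)\|_{\Co_3\to\Co_1}\le C\delta .
\]
By Lemma~\ref{linear}(a) and a Neumann series, this linear equation has exactly one solution with given $\Pi_+v(0)$, both for the weight $0$ and for the weight $\gamma$. Hence $\|v\|_{3,\gamma}\le C\delta$, and $b_s=F(b)+R$ with $|R|\le C\delta e^{\gamma s}$. Since $|DF|\le C\delta$ in the region concerned, the equation
\[
 x(s)=\int_{-\infty}^s\bigl(F(b+x)-F(b)-R\bigr)\,ds'
\]
is solved by contraction, with $|x|\le C\delta e^{\gamma s}$. Take $\beta=b+x$. Finally, distinct elements of $\W$ satisfy $(\log|\beta-\tilde\beta|)_s\to0$, because $DF(0)=0$.
\end{proof}

After a shift, the lemma applies to each $h\in\A$ and each $\gamma<\lambda_+$. It defines an equivariant map $h\mapsto\beta(h)$. Both $h$ and $\Psi(\beta)$ solve \eqref{smrf}, so (L2) and interpolation give the estimate of Theorem~\ref{main}(2) in every $C^j$.

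\begin{lemma}\label{chart}
For small $\eps,\rho$, each $(\beta,z)\in\W^\eps\times\{z\in E_+:|z|\le\rho\}$ determines a solution $X(\beta,z)=\Psi(\beta)+u$ on $(-\infty,0]$, with $\Pi_+u(0)=z$ and $\|u\|_{3,\gamma}\le C|z|$. On $\{\En_c(\beta(0))<\eps,\ |z|<\rho\}$ the map $X$ is an equivariant homeomorphism onto an open subset of $\A$. The function $z(s)=\Pi_+u(s)$ satisfies
\begin{equation}\label{zode}
 |z_s-Lz|\le C(|\beta|+|z|)|z| .
\end{equation}
\end{lemma}
\begin{proof}
The equation for $u$ is $u_s=Lu+\U(\Psi(\beta)+u)-\U(\Psi(\beta))$. By Lemma~\ref{linear}(a), it is a contraction problem on a small ball for $\|\cdot\|_{3,\gamma}$. Each solution in this ball satisfies $\|u\|_{3,\gamma}\le C|\Pi_+u(0)|$, and the fixed point is Lipschitz in $(\beta,z)$. By (L2), $X(\beta,z)\in\A$.

For $s\le0$, the shift $u(\cdot+s)$ lies in the same ball and solves the problem with data $(\beta(\cdot+s),z(s))$. Hence $\|u(s)\|_3\le C|z(s)|$, which gives \eqref{zode}. In particular $|z|$ increases with $s$. It also follows that $z$ solves an ordinary differential equation $z_s=Z(\beta(s),z)$, with $Z$ continuous and Lipschitz in $z$. So the germ of $X(\beta,z)$ determines $(\beta,z)$.

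It remains to show that $X$ is open. Let $\tilde h$ be uniformly close to $h=X(\beta,z)$ on $(-\infty,s_*]$, where we may take $s_*$ very negative. By Lemma~\ref{track}, $S_{s_*}\tilde h$ lies in the image of $X$. As a map into solutions on $(-\infty,0]$, $X$ is a continuous injection of a compact space. So the parameters of $S_{s_*}\tilde h$ are close to those of $S_{s_*}h$. Solving the equations for $\beta$ and $z$ from time $s_*$ to time $0$ shows that $\tilde h=X(\tilde\beta,\tilde z)$ with $(\tilde\beta,\tilde z)$ close to $(\beta,z)$.
\end{proof}

\subsection{Ricci-flow time translation}
Put $\mathsf R=-2\Ric_{\bg}$. The following construction is that of \cite[Lemma 6.10]{Li}, where it is stated for principal solutions.

\begin{lemma}\label{translation}
Time translation lifts to a continuous action $T_\theta$ of $\R$ on $\A$. It commutes with $G$, preserves $\beta(h)$, and satisfies $S_cT_\theta=T_{e^c\theta}S_c$. Given $\eta>0$, if $|\theta|$ and $\sup_{s\le1}\|h\|_3$ are small enough, then
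\begin{equation}\label{phase}
 \|T_\theta h(s)-h(s)-\theta e^s\mathsf R\|_3\le\eta|\theta|e^s\qquad(s\le0).
\end{equation}
\end{lemma}
\begin{proof}
Let $h$ come from a flow $g_{\rm RF}$ with gauge $\phi_s$. For small $|\tau|$ put $g(s,\tau)=e^s\phi_s^*g_{\rm RF}(-e^{-s}(1-\tau))$, so that $\partial_\tau g=-2\Ric_g$. This metric is recovered from $h|_{[s-1,s+1]}$ by integrating the gauge velocity. By (L2), all its derivatives are uniformly bounded and depend continuously on $h$. The same is true of its local slice representative $\chi(s,\tau)^*g(s,\tau)=\bg+\tilde h(s,\tau)$, where $\chi(s,0)=\mathrm{Id}$ \cite[Section 2.4]{Li}.

Set $\tau=\theta e^s$. The maps $\phi_s\circ\chi$ put the translated flow in the slice. Their velocity therefore differs from the one required in (L4) by a Killing field $K(s,\tau)$ \cite[Section 2.4]{Li}. Since $K(s,0)=0$, we have $|K|\le C|\theta|e^s$. So $\partial_sa=-K\circ a$ has a solution in $G$ with $a=\mathrm{Id}+O(|\theta|e^s)$. Put $T_\theta h=a^*\tilde h$. This depends continuously on $(\theta,h)$, by dominated convergence.

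By (L4), $\phi^\theta=\phi\circ\chi\circ a$ is the only gauge of the translated flow with $\phi_s^{-1}\phi^\theta_s\to\mathrm{Id}$. The group law and the commutation relations follow from this characterization. When $h=0$ and $\tau=0$ we have $\partial_\tau\tilde h=\Pi_\Sl\mathsf R=\mathsf R$. Also $\|a^*\tilde h-\tilde h\|_3\le C|\tau|\|\tilde h\|_4$. These two facts give \eqref{phase}, and Lemma~\ref{track} shows that $\beta$ is preserved.
\end{proof}

\subsection{The global product}
\begin{proof}[Proof of Theorem~\ref{main}]
In the chart of Lemma~\ref{chart}, write $z=w+\sigma\mathsf R$ with $w\in E_0$. Fix a small $\eta>0$. There are $\theta_0>0$ and a neighborhood of $0\in\A$ on which
\begin{equation}\label{two}
 |z_s-Lz|\le\eta|z|,\qquad |z(T_\theta h)-z(h)-\theta\mathsf R|\le\eta|\theta|\quad(|\theta|\le\theta_0).
\end{equation}
Choose new $\eps$ and $\rho\le\theta_0|\mathsf R|/10$ so small that this neighborhood contains $\{\En_c(\beta(0))\le2\eps,\ |z|\le2\rho\}$. Put
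\[
 \mathsf r=\max\{\En_c(\beta(0))/\eps,\ |w|/\rho\},\qquad \Sigma=\{\sigma=0,\ \mathsf r<2\},\qquad \Lambda=\{\sigma=0,\ \mathsf r=1\}.
\]

\emph{A section for $T$.} Suppose that $h,T_\theta h\in\Sigma$ with $\theta\ne0$. By \eqref{two}, $|\theta|>\theta_0$. Choose $c>0$ with $e^{-c}|\theta|=\theta_0$. Then $S_{-c}h$ and $T_{\pm\theta_0}S_{-c}h=S_{-c}T_\theta h$ both have $|z|<2\rho$, contradicting \eqref{two}. Next, if $h'$ is near a point of $\Sigma$, the intermediate value theorem gives $\theta$ with $|\theta|\le2|\sigma(h')|$ and $T_\theta h'\in\Sigma$. Thus $(\theta,h)\mapsto T_\theta h$ is a homeomorphism from $\R\times\Sigma$ onto an open set $\mathscr O$. From now on we extend $w$ and $\mathsf r$ from $\Sigma$ to $\mathscr O$ by $T$-invariance.

\emph{A section for $S$.} For $h\in\Sigma$ and small $|c|$ we have $z(S_ch)=w+cLw+O(\eta|c||w|)$. Since $Lw\in E_0$, the translation that returns $S_ch$ to $\Sigma$ has size $O(\eta|c||w|)$. Hence $w(S_ch)=w+cLw+O(\eta|c||w|)$. By the commutation relation, this holds for all $h\in\mathscr O$. So along an $S$-orbit in $\mathscr O$, either $w\equiv0$ or $|w|$ grows at a logarithmic rate at least $\lambda_+/2$. With \eqref{loj}, it follows that $\mathsf r$ is strictly increasing unless it vanishes, and $\{\mathsf r=0\}$ is the $T$-orbit $\A_0$ of zero.

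Every $S$-orbit lies in $\mathscr O$ for $c\ll0$, with $\mathsf r\to0$ as $c\to-\infty$. Since $\Sigma\cap\{\mathsf r\le1\}$ is compact, there is $c_0>0$ with $S_c\{\mathsf r\le1\}\subset\mathscr O$ for $|c|\le c_0$. So $\{\mathsf r\le1\}$ is backward invariant, and each $S$-orbit outside $\A_0$ meets $\{\mathsf r=1\}$ exactly once, at a time that depends continuously on the starting point. Therefore
\begin{equation}\label{polar}
 \R\times\R\times\Lambda\longrightarrow\A\setminus\A_0,\qquad(\theta,c,h)\longmapsto T_\theta S_ch,
\end{equation}
is a homeomorphism. Moreover, $T_\theta S_ch\to T_{\theta_1}0$ if and only if $c\to-\infty$ and $\theta\to\theta_1$. Indeed, $S_c\Lambda\to0$ uniformly as $c\to-\infty$. Conversely, if $h'=T_\theta S_ch$ tends to a point of $\A_0$, then for each $c_1$ we eventually have $\mathsf r(S_{c_1}h')<1$, that is, $c<-c_1$. The product structure of $\mathscr O$ then gives $\theta\to\theta_1$.

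\emph{The conjugacy.} Give $\W\times E_+$ the actions in part (3) of the theorem. It contains $\Lambda$ through the coordinates $(\beta,w)$, and both \eqref{polar} and the convergence criterion hold in it. Define $\Theta$ to be the identity in the coordinates \eqref{polar}, and set $\Theta(T_\theta0)=(0,\theta\mathsf R)$. This is a homeomorphism that intertwines the actions and has first component $\beta(h)$. It is $G$-equivariant because $\Lambda$ is $G$-invariant.
\end{proof}

\subsection{The moduli space}
\begin{proof}[Proof of Corollary~\ref{moduli}]
By Theorem~\ref{main}, $\mathscr M$ is the quotient by $G$ of the space of nonconstant orbits issuing from zero for a $G$-invariant gradient flow of $\mathcal F=\En(b)+\frac12\langle Lw,w\rangle$ on $K\oplus E_0$. By the \L ojasiewicz inequality, orbits near zero in $\{0\le\mathcal F\le\eps\}$ have length $O(\eps^{1-\vartheta'})$ for some $\vartheta'<1$. Following the flow backward thus defines a continuous retraction $\pi$ of $\{\mathcal F\ge0\}$ onto $\{\mathcal F=0\}$ near zero.

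Fix a small $\eps$. The sets $\Lambda_\eta=\{\mathcal F=\eps,\ |\pi|\le\eta\}$, $0\le\eta\le\eps$, are compact and decrease to $\Lambda_0$, and $\mathscr M=\Lambda_0/G$. The flow identifies $N_\eta=\{0<\mathcal F\le\eta,\ |\pi|\le\eta\}$ with $\Lambda_\eta\times(0,\eta]$. The families $N_\eta$ and $P_\delta=\{\mathcal F>0\}\cap B_\delta$ are cofinal in each other. By continuity of \v Cech cohomology,
\[
 \check H^*(\mathscr M)=\varinjlim\check H^*(\Lambda_\eta/G)=\varinjlim\check H^*(N_\eta/G)=\varinjlim\check H^*(P_\delta/G).
\]
Invariant polynomials embed $P_\delta/G$ as a subanalytic set. By Hardt triviality \cite[Chapter 9]{vdD}, for small $\delta$ it is the product of an interval and the space in the statement.

The same argument on $K$ alone shows that $\W\ne\{0\}$ exactly when $\En$ takes positive values arbitrarily near zero.
\end{proof}

\section{Approximate gradient trajectories}\label{sec:tame}
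This section is finite-dimensional and has its own notation. All sets, and all functions other than functions of time, are semialgebraic. We use cell decomposition and semialgebraic choice \cite{vdD} freely.

A $C^1$ curve $z(t)$, $t\to\infty$, is \emph{tame} if $\psi(z(t))$ has bounded variation on some half-line for every bounded function $\psi$. Indicator functions show that a tame curve eventually stays in any given set or in its complement. So every function of a tame curve is eventually $C^1$ in $t$, eventually has constant sign, and has a limit in $[-\infty,\infty]$.

\begin{theorem}[Tame approximation]\label{tame}
Let $f$ be a polynomial on $\R^n$, and let $p,\ell\ge1$ be integers. Let $x:[0,\infty)\to\R^n\setminus\{0\}$ be a $C^1$ curve with
\[
 x(t)\to0,\qquad\int_0^\infty|x|^\ell\,dt<\infty,\qquad|x'-\nabla f(x)|\le C|x|^{p+\ell}.
\]
Then there is a tame curve $z$ with $|x-z|=O(|x|^p)$.
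\end{theorem}

We argue by induction on the dimension of a set that $x$ approaches. The projection of $x$ to this set is tame by induction, and we control the normal displacement using bounded functions that increase up to integrable errors.

\subsection{Reduction to a tube}
The following estimate is familiar from Lipschitz stratifications; compare \cite{NV}.

\begin{lemma}\label{logder}
For a function $\psi$ on an open set $U\subset\R^j$ there is a closed set $\Sigma\supset\partial U$ of dimension less than $j$ such that $\psi$ is smooth on $U\setminus\Sigma$ and $|\nabla\psi|\le C|\psi|/\operatorname{dist}(\cdot,\Sigma)$.
\end{lemma}
\begin{proof}
On each open cell we may assume that $\psi$ is nonzero and analytic, and solves an irreducible polynomial equation $P(u,\psi)=0$. Let $P_0(u)$ be the product of the discriminant, the leading coefficient, and the constant coefficient. Put in $\Sigma$ the boundaries of the cells and all $u$ with $P_0(u+i\tau e_m)=0$ for some real $\tau$ and some coordinate vector $e_m$. In each coordinate direction, $\psi$ continues holomorphically and without zeros to a disc of radius $\operatorname{dist}(u,\Sigma)$. There it is constant or takes each value at most $\deg P$ times. So the image of $\log\psi$ contains no large disc, and Bloch's theorem gives the bound.
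\end{proof}

Suppose that Theorem~\ref{tame} fails for $x$. To make normal spheres connected, regard $\R^n$ as a subspace of $\R^{n+1}$, with $f$ independent of the new variable. Write $d_S$ for the distance to a closed set $S$. Call $S$ \emph{resolved} if eventually $x(t)\notin S$, and $\phi(x(t))$ has bounded variation on a half-line whenever $\phi$ is bounded and locally Lipschitz, with $|\nabla\phi|\le C/d_S$, on an open set containing a tail of $x$.

If all sets of dimension less than $n$ were resolved, $x$ would be tame by Lemma~\ref{logder}. So there is an unresolved set $S$ of least dimension $j<n$. We will prove that it is resolved.

If $S'$ is resolved, then $\min\{d_S/d_{S'},1\}$ converges along $x$, and a positive limit makes $S$ resolved. This observation shows that finite unions of resolved sets are resolved. We may therefore assume that $0\in S$ and that $S$ is the closure of the graph $Z$ of an analytic map with bounded derivative over an open subset of a coordinate $j$-plane. If $j=0$, then $Z=\{0\}$. The same observation gives
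\begin{equation}\label{thin}
 d_S(x(t))=o\bigl(d_{S'}(x(t))\bigr)\qquad\text{whenever }\dim S'<j .
\end{equation}
Below, $S'$ always denotes such a set, and $d_{S'}$ means $1$ if $j=0$.

By Lemma~\ref{logder}, every function on $Z$ satisfies $|\nabla\psi|\le C|\psi|/d_{S'}$ for some $S'$. Apply this to the derivative of the graph and to an orthonormal normal frame $E(z)$. On a tube $\{d_S<\eps d_{S'}\}$ we can then write
\[
 x=z+rE(z)\theta,\qquad z\in Z,\quad r=d_S(x),\quad\theta\in\mathbb S^{n-j},
\]
and $z$ is a smooth function of $x$ with bounded derivative. Since every $S'$ is resolved, $z(t)$ is tame. A property of points of $Z$ is called \emph{generic} if it holds along a tail of $z(t)$. It then holds on the ball of radius $C^{-1}d_{S'}$ about $z(t)$, for some $S'$.

A \emph{scale} is a positive function $\rho$ on $Z$. It is \emph{upper} if $r(t)=O(\rho(z(t)))$, and \emph{lower} otherwise. Each $d_{S'}$ is upper. If $j\ge1$, then $|z|^p$ is lower, because the theorem is assumed to fail.

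\subsection{Two coordinate systems}
We use coordinates $(a,y)$ of two kinds. In each, $y$ ranges over a fixed sphere or ball, and the fibre over $a$ has size $R=R(a)$.

\emph{Spherical coordinates.} Here $a=(z,r)\in Z\times\R$, $y=\theta$, and $R=r$. A \emph{band} is a set $\{\rho_-(z)<r<\rho_+(z)\}$ over a generic subset of $Z$, with $\rho_-$ lower or zero and $\rho_+$ upper. A property of $a$ is \emph{generic} if it holds on a band.

\emph{Conformal coordinates.} Let $j\ge1$, and let $\rho\ge|z|^p$ be a scale with $\rho/d_{S'}\to0$ along $z(t)$ for every $S'$. Then $|\nabla\rho|\to0$. With $v^*=v/|v|^2$, put
\[
 x=a+w,\qquad w=\rho(a)\bigl(E(a)y^*-\tfrac12\nabla\rho(a)\bigr)^*,\qquad a\in Z,\quad|y|\le K,\quad R=\rho(a).
\]
This map is smooth also at $y=0$. After dilation by $1/\rho$, it is generically as $C^1$-close as we wish to the identity on balls of bounded radius. So $(a,y)$ are coordinates, and they agree with $(z,r\theta/\rho)$ up to a $C^1$-small error at this scale.

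In both systems, every property of $a$ or its negation is generic. Estimates are understood to hold generically, and $o(1)$ denotes a quantity that is generically smaller than any given positive constant. We have
\begin{equation}\label{scale}
 R|\nabla\psi|\le C|\psi|\ \text{ for every }\psi(a),\qquad R|\nabla\psi|=o(1)\ \text{ if $\psi$ is bounded}.
\end{equation}
For conformal coordinates this is clear. For spherical coordinates, apply Lemma~\ref{logder} on $Z\times\R$. Over a generic subset of $Z$, the exceptional set consists of graphs $r=\rho_i(z)$. On a band, $r\ge4\rho_i$ or $r\le\rho_i/4$, and $\rho_i$ varies by at most a factor $2$ within distance $r$ of $z$. So the exceptional set is at distance at least $C^{-1}r$. This proves the first estimate, and subtracting the generic limit of $\psi$ gives the second.

A \emph{control form} is a finite sum $\omega(v)=\sum|d\psi_i(v)|$ with bounded functions $\psi_i(a)$. By \eqref{scale},
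\begin{equation}\label{small}
 \omega(v)\le o(1)\,|da(v)|/R .
\end{equation}
In both systems there is a control form $\omega_0$ such that
\begin{equation}\label{metric}
 |dx|^2=|(I-B)\,da|^2+R_1^2\,|dy+\Omega\,da|^2,\qquad R^{-1}|Bv|+|\Omega v|\le\omega_0(v),
\end{equation}
with $B$ symmetric and $R_1=(1+o(1))R$. For spherical coordinates, split $dx$ into its tangential and normal parts and take $\omega_0=C|dE|$. For conformal coordinates, let $\mathsf Q$ be the reflection in $w^\perp$. Then $\mathsf Q\,dw=|w|^2d(w^*)$. Also $\mathsf Q\,da=da+w\,d\rho/\rho$, since $w^*$ has tangential part $-\nabla\rho/2\rho$. Hence
\[
 \mathsf Q\,dx=da+\frac{|w|^2}{\rho}\,d(\rho w^*)=da+\frac{|w|^2}{\rho}\bigl(E\,d(y^*)+(dE)y^*-\tfrac12d\nabla\rho\bigr).
\]
This gives \eqref{metric} with $R_1=|w|^2/(\rho|y|^2)$ and $\omega_0=C|dE|+C|d\nabla\rho|$. The operator $B$ is a combination of a shape operator and $\nabla^2\rho$. The purpose of these coordinates is that no term $y\,d\log\rho$ appears.

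For a function $H$ put $\sigma_H=R^{-2}|\nabla_yH|$. By \eqref{metric}, its Euclidean gradient $v$ satisfies
\begin{equation}\label{grad}
 dy(v)=R_1^{-2}\nabla_yH+O(\omega_0(v)),\qquad R^{-1}|da(v)-\nabla_aH|\le C(\sigma_H+\omega_0(v)).
\end{equation}

\begin{lemma}\label{transport}
Let $H(a,y)$ be $C^1$, with $y$ in any bounded set. There is a control form $\omega$ such that, for generic $a$,
\begin{enumerate}
\item[(a)] $|\partial_aH(v)|\le|\nabla_yH|\,\omega(v)$ for all $v$, wherever $H=0$;
\item[(b)] $|\partial_aH(v)|\le(1+|\nabla_yH|)\,\omega(v)$ for all $v$, wherever $|H|$ is below a given constant;
\item[(c)] $R|\nabla_aH|\le C(|H|+|\nabla_yH|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Along a section $y(a)$ of $\{H=0\}$ we have $\partial_aH=-\langle\nabla_yH,dy\rangle$. By \eqref{scale}, $R|\partial_aH|\le|\nabla_yH|$ generically on every section, hence, by semialgebraic choice, on all of $\{H=0\}$. So the covectors $\partial_aH/|\nabla_yH|$ over $a$ form a bounded set. Choose sections whose covectors are a basis of its span, with at least half the maximal volume. By Cramer's rule, every other covector is a combination of these with coefficients of size at most $2$. The coordinates of the chosen sections give $\omega$, proving (a).

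For (b), apply (a) to $H-y_0$, with an additional bounded variable $y_0$. For (c), note that by \eqref{scale} the ratio of the two sides is generically bounded along every section. Choose a section on which it is at least half the minimum of its fibrewise supremum and the unbounded function $1/|a|$.
\end{proof}

For any function $c(a)$, part (c) and \eqref{grad} give
\begin{equation}\label{base}
 R^{-1}|da(v)-\nabla c|\le C\bigl(\sigma_H+R^{-2}|H-c|+\omega_0(v)\bigr).
\end{equation}
Here and below, $\nabla c$ is the gradient on the base.

Along our curve put $\sigma=\sigma_f$. The letter $\eta$ denotes an expression $\omega(x')+C|a|^\ell$, with $\omega\ge\omega_0$ a control form and $C\ge1$. We write $\eta[c]=\omega(\nabla c)+C|a|^\ell$, with the same $\omega$ and $C$; this is a function of $a$ alone. Since $|x'-\nabla f|\le CR|a|^\ell$, there is such an expression $\eta_0$ with
\begin{equation}\label{curve}
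 |y'-R_1^{-2}\nabla_yf|\le\eta_0,\qquad R^{-1}|a'-\nabla c|\le C\bigl(\sigma+R^{-2}|f-c|+\eta_0\bigr).
\end{equation}
By \eqref{small}, every $\eta$ then satisfies
\begin{equation}\label{compare}
 \eta=(1+o(1))\,\eta[c]+o(1)\bigl(\sigma+R^{-2}|f-c|\bigr).
\end{equation}

\subsection{The length estimate}
For each value $c$ of $f(a,\cdot)$, choose a point $\gamma(a,c)$ of the level set at which $|\nabla_yf|$ is least. There are finitely many levels $c_1(a)<c_2(a)<\cdots$, including the extreme values, between which the coordinates of $\gamma$ are smooth, with first and second $c$-derivatives of constant sign. Then $|\partial_c\gamma|\le C/\min_i|c-c_i|$. Since $\langle\nabla_yf,\partial_c\gamma\rangle=1$, we get
\begin{equation}\label{BL}
 \min_i|f-c_i|\le C|\nabla_yf|=CR^2\sigma .
\end{equation}

\begin{lemma}\label{length}
In either coordinate system there are $\eta$, $C$, and a generic set such that $\int_I(\sigma+|y'|)\,dt\le C+\int_I\eta\,dt$ on every interval $I$ that the curve spends over this set.
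\end{lemma}
\begin{proof}
Between consecutive levels $c_i$, a signed sum $U(a,c)$ of the coordinates of $\gamma$ satisfies $\partial_cU\ge|\partial_c\gamma|$. So $u=U(a,f)$ is bounded and $|\nabla_yu|\ge1$. Lemma~\ref{transport}(b) and \eqref{curve} give
\begin{equation}\label{mono}
 u'\ge|\nabla_yu|\,(\sigma/2-\eta)
\end{equation}
for some $\eta$. Apply also Lemma~\ref{transport}(a) to $f(a,y)-f(a,\hat y)$. It gives a control form $\omega_1$ with
\begin{equation}\label{pair}
 |\partial_af(a,y)-\partial_af(a,\hat y)|\le|\nabla_yf(a,y)|\,\omega_1,\qquad\hat y=\gamma(a,f(a,y)).
\end{equation}
Enlarge $\eta$ so that $\eta\ge\eta_0+\omega_1(x')$, and fix it. Divide the $(a,c)$-space by finitely many graphs into strips, such that on each strip the nearest level $c_i$ is fixed and the inequality $\sigma(a,\gamma(a,c))\ge4\eta[c_i]$ holds everywhere or nowhere. By \eqref{compare} and \eqref{BL}, $\eta=(1+o(1))\eta[c_i]+o(\sigma)$.

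On a strip where the inequality holds, \eqref{mono} gives $u'\ge\sigma/6$. On any other strip, use instead $u=(f-c_i)/(R^2\eta[c_i])$. This is bounded by \eqref{BL}, and $|\nabla_yu|=\sigma/\eta[c_i]$. At $\hat y$ this quantity is at most $4$. So Lemma~\ref{transport}(b) at $\hat y$, together with \eqref{pair}, gives $|\partial_au|\le\omega_2+|\nabla_yu|\,\omega_1$ for a new control form $\omega_2$. Therefore
\[
 u'\ge\frac{\sigma}{\eta[c_i]}\Bigl(\frac\sigma3-2\eta[c_i]\Bigr)-\omega_2(x')\ge\sigma-7\eta[c_i]-\omega_2(x').
\]
Thus on every strip $\sigma\le6u'+\tilde\eta$, for a larger expression $\tilde\eta$.

Integrate this over the maximal time intervals spent in one open strip. Generically $u$ extends continuously to the two boundary graphs, where its values are bounded functions of $a$. Include their differentials in $\tilde\eta$. An interval that returns to the same graph contributes at most $\int\tilde\eta$ to the increment of $u$. The intervals that cross the strip alternate in direction, so their increments cancel in pairs up to $\int\tilde\eta$. The total increment is at most $C+C\int_I\tilde\eta$.

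Finally, at almost every time spent on a graph $f=b(a)$ we have $(f-b)'=0$. Lemma~\ref{transport}(a) for $f-b$ and \eqref{curve} then give $\sigma\le\tilde\eta$, after enlarging $\tilde\eta$. Since $|y'|\le2\sigma+\eta_0$, the lemma follows.
\end{proof}

\subsection{Motion in a band}
We now use spherical coordinates. Put
\[
 \Delta_k=c_{k+1}-c_k,\qquad\delta_k=\Delta_k/r^2,\qquad u_k=(f-c_k)/\Delta_k .
\]
Where $\frac14\le u_k\le\frac34$, \eqref{BL} gives $\sigma\ge C^{-1}\delta_k$. So \eqref{mono} holds there for $u_k$, with some $\eta\ge\eta_0$. By \eqref{compare}, on a band each gap is of one of two types:
\begin{align}
 \text{\emph{narrow}:}\quad&\delta_k\le C\eta[c_k];\label{narrow}\\
 \text{\emph{wide}:}\quad&\eta\le\sigma/4\ \text{ and }\ u_k'\ge C^{-1}\sigma\quad\text{whenever }\tfrac14\le u_k\le\tfrac34 .\label{wide}
\end{align}
The levels $u_k=\frac12$ of the wide gaps cut the range of $f$ into zones. Choose one level $c_i$ in each zone, and let $c_{i(t)}$ belong to the zone of $x(t)$.

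\begin{lemma}\label{band}
There are a band $\mathcal B$ and a constant $C_0$ such that, on every interval $I$ spent in $\mathcal B$, the index $i(t)$ is nondecreasing and
\[
 \int_I\bigl(|\theta'|+r^{-1}|a'-\nabla c_{i(t)}|\bigr)\,dt\le C_0 .
\]
\end{lemma}
\begin{proof}
Monotonicity follows from \eqref{wide}. Let $\bar\delta$ be the sum of the $\delta_k$ over the narrow gaps of the current zone. By \eqref{BL}, $r^{-2}|f-c_k|\le C\sigma+\bar\delta$ for every level $c_k$ in this zone. Then \eqref{narrow} and \eqref{compare} give $\bar\delta\le C\eta+o(1)(\sigma+\bar\delta)$. So \eqref{curve} yields
\[
 r^{-1}|a'-\nabla c_{i(t)}|\le C(\sigma+\eta).
\]
Enlarge $\eta$ to dominate the expression in Lemma~\ref{length}. Each bounded function $\psi$ occurring in $\eta$ satisfies $\psi'=\langle\nabla\psi,\nabla c_{i(t)}\rangle+o(1)(\sigma+\eta)$. For each index, the first term has constant sign on a band. The index changes a bounded number of times, so $\int_I\eta\le C+o(1)\int_I(\sigma+\eta)$. Combining this with Lemma~\ref{length} bounds $\int_I(\sigma+\eta)$.
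\end{proof}

\begin{lemma}\label{noreturn}
If $r=o(\rho)$ for every upper scale $\rho$, then the curve eventually stays in every band.
\end{lemma}
\begin{proof}
Otherwise $j\ge1$, and there is a lower scale $\rho$ such that $r\le\rho$ at arbitrarily late times. Shrink $\mathcal B$ so that the $\Delta_k$ are ordered and satisfy \eqref{scale} on it, and so that $r|\nabla\psi|$ is below a small constant $\eps_0$ for the functions $\psi$ in \eqref{narrow}. Put $K=4e^{2C_0+1}$. By enlarging $\rho$, we may assume that $\mathcal B$ contains the annulus $\{\rho/2\le r\le2K\rho\}$, and contains $a(t)$ at all late times with $r\ge\rho/2$.

Let $l=\log(r/\rho)$ and $\lambda_i=dl(\nabla c_i)$. Note that $|dl|\le2/r$. After multiplying $\rho$ by a large constant, each $\lambda_i$ has constant sign on the annulus. In the rest of the proof, ``generic'' and $o(1)$ refer to $z$ alone.

\emph{Step 1: excursions.} Since $r/\rho$ is unbounded, the curve makes infinitely many excursions from $r=4\rho$ to $r=K\rho$ and back. By Lemma~\ref{band}, $\int\lambda_{i(t)}\,dt\ge1$ on an outward passage across $\{4\rho\le r\le K\rho\}$, and this integral is at most $-1$ on an inward passage. Hence there are indices $i<i'$ with $\lambda_i>0>\lambda_{i'}$ such that, on infinitely many excursions, the outward passage contains an interval $I$ with
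\begin{equation}\label{exc}
 i(t)=i\ \text{ on }I,\qquad\int_I\lambda_i\,dt\ge C^{-1},
\end{equation}
and the inward passage visits zone $i'$. Let $\delta=\delta_k$ belong to the largest gap between $c_i$ and $c_{i'}$. By \eqref{scale} and the opposite signs,
\begin{equation}\label{lam}
 r^{-1}|\nabla c_m-\nabla c_i|+|\lambda_m|\le C\delta\qquad(i\le m\le i').
\end{equation}
It follows that no control form $\omega$ in the variable $z$ satisfies
\begin{equation}\label{bad}
 \delta\le\omega(\nabla c_i)+C|z|^\ell\qquad\text{on }\{4\rho\le r\le K\rho\}.
\end{equation}
Indeed, \eqref{bad} and Lemma~\ref{band} would give $\int_I\lambda_i\le C\int_I(\omega(z')+|z|^\ell)+o(1)C_0$. This tends to zero because $z$ is tame, contrary to \eqref{exc}.

In particular the gap $k$ is wide. For by Lemma~\ref{transport}(b) with fibre variable $l$, the form in \eqref{narrow} is bounded on the annulus by a form in $z$ plus $C\eps_0|dl|$. So \eqref{narrow} and \eqref{lam} would imply \eqref{bad}.

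\emph{Step 2: all errors are small compared with $\delta$.} Let $(\tilde z,y)$ be the conformal coordinates for $\rho$. Write $\omega$ for control forms in $z$ and $\tom$ for control forms in $\tilde z$. On $\{1\le|y|\le\frac32K\}$, the $C^1$-closeness of the two coordinate systems and Lemma~\ref{transport}(b) give
\begin{equation}\label{convert}
\begin{aligned}
 \omega&\le\tom+o(1)|dy|,&\quad|dy|&\le C(|dl|+|d\theta|)+\omega,\\
 \tom&\le\omega+o(1)(|dl|+|d\theta|),&\quad|d(y/|y|)|&\le o(1)|dl|+C|d\theta|+\omega .
\end{aligned}
\end{equation}
In each inequality, the form on the right is chosen in terms of the left side. Let $v_m$ be the Euclidean gradient of $c_m(z,r)$, for $i\le m\le i'$. In spherical coordinates $\omega_0$ is a form in $z$, and \eqref{grad} and \eqref{lam} give
\begin{equation}\label{vm}
 |d\theta(v_m)|\le C\omega_0(v_m),\qquad|dl(v_m)|\le C(\delta+\omega_0(v_m)),\qquad|v_m-v_i|\le Cr\delta .
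\end{equation}
They also give $\omega(v_m)=(1+o(1))\omega(\nabla c_m)$ for $\omega\ge\omega_0$.

Now regard $c_i$ as a function of $(\tilde z,y)$. By \eqref{grad}, \eqref{convert}, and \eqref{vm}, $\sigma_{c_i}+|dy(v_i)|\le C\delta+\tom(v_i)$ for some $\tom$. Fix $y_0$ with $|y_0|=2$, and let a tilde on a function denote its restriction to $y=y_0$. The annular fibres are connected, so $\rho^{-2}|c_i-\tilde c_i|\le C\sup\sigma_{c_i}$, with the supremum taken over the fibre. Also $\delta\asymp\tilde\delta$. By \eqref{base} and \eqref{small}, every sufficiently large $\tom$ therefore satisfies
\[
 \tom(v_i)=(1+o(1))\,\tom(\nabla\tilde c_i)+o(\delta).
\]
If $(\tom(\nabla\tilde c_i)+|\tilde z|^\ell)/\tilde\delta$ had a positive limit for some $\tom$, then \eqref{convert} and \eqref{vm} would give \eqref{bad}. So all these limits vanish. Using \eqref{convert} and \eqref{vm} again, we obtain, for all $\omega$ and $\tom$ and all $i\le m\le i'$,
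\begin{equation}\label{good}
 \omega(v_m)+\tom(v_m)+\tom(\nabla\tilde c_m)+|z|^\ell=o(\delta).
\end{equation}

\emph{Step 3: a barrier.} By \eqref{exc} and \eqref{lam}, $\int_I\delta\ge C^{-1}$. Also $u_k\le\frac12$ on $I$. So \eqref{wide} shows that $u_k\le\tau_0$ at the start of $I$, for a constant $\tau_0\in(\frac14,\frac12)$. For $\tau\in(\tau_0,\frac12)$ put $b=c_k+\tau\Delta_k$.

Apply \eqref{BL} in conformal coordinates on the ball $|y|\le2$. For all but finitely many $\tau$, it gives $\sigma\ge C^{-1}\tilde\delta$ on $\{f=\tilde b\}$. Fix such a $\tau$. On this level, Lemma~\ref{transport}(a) gives $(f-\tilde b)'\ge|\nabla_yf|(\sigma/2-\eta)$. By \eqref{compare} and \eqref{good}, $\eta=o(\sigma)$. Hence
\begin{equation}\label{inner}
 (f-\tilde b)'>0\qquad\text{whenever }f=\tilde b\text{ and }|y|\le2 .
\end{equation}

By \eqref{convert}--\eqref{good}, $|d(y/|y|)(v_m)|=o(\delta)$. So \eqref{grad} shows that the $y$-derivatives of $c_k$ and $c_{k+1}$ along the sphere $|y|=2$ are $o(\Delta_k)$. On this sphere, $\varphi=(\tilde b-b)/\Delta_k$ is therefore $o(1)$ in $C^1$. Extend $\varphi$ to $|y|\ge2$ so that it vanishes for $|y|\ge3$ and $|\varphi|+|\nabla_y\varphi|=o(1)$.

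Consider a time at which $|y|\ge2$ and $u_k=\tau+\varphi$, and return to spherical coordinates. By \eqref{wide}, $u_k'\ge C^{-1}\sigma$, and $\sigma\ge C^{-1}\delta$. If moreover $|y|\le3$, then \eqref{curve}, \eqref{lam}, and \eqref{good} give $|l'|+|\theta'|\le C\sigma$ and $\omega(x')=o(\sigma)$ for every form $\omega$ in $z$. So $\varphi'=o(\sigma)$ by Lemma~\ref{transport}(b). In either case
\begin{equation}\label{outer}
 (u_k-\tau-\varphi)'>0 .
\end{equation}
The function $b^*$ equal to $\tilde b$ on the ball $|y|\le2$, and to $b+\varphi\Delta_k$ outside it, is continuous. By \eqref{inner} and \eqref{outer}, at late times $f-b^*$ can cross zero only upward. But it is negative at the start of each interval $I$, and positive at each visit to zone $i'$ on an inward passage. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tame}]
Suppose first that $r/\rho\not\to0$ for some upper scale $\rho$. By \eqref{thin}, and since $|z|^p$ is lower, $\rho$ defines conformal coordinates. They contain a tail of the curve. All control forms are integrable along it, since the sets $S'$ are resolved. By Lemma~\ref{length}, $y$ has finite length. Its limit is nonzero, so $r\asymp R$.

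Otherwise Lemma~\ref{noreturn} applies, and we use spherical coordinates. By Lemma~\ref{band}, $y=\theta$ has finite length and $i(t)$ is eventually constant. For bounded $\psi(a)$, the derivative $\psi'$ is the sum of $\langle\nabla\psi,\nabla c_i\rangle$, which eventually has constant sign, and an integrable function. So again all control forms are integrable.

In both cases $r>0$ eventually. Let $\phi$ be as in the definition of a resolved set. Then $|\nabla_y\phi|\le C$ near the curve. Lemma~\ref{transport}(b), applied where $\phi$ is $C^1$, gives $|d\phi|\le C|dy|+\omega$ almost everywhere. By mollification, this bound holds along the curve. So $\phi(x(t))$ has bounded variation. Thus $S$ is resolved, contrary to its choice.
\end{proof}

\section{Finite-order parametrization of slow solutions}\label{sec:finite}
Theorem~\ref{tame} diagonalizes the linearized reduced equation up to integrable terms. The truncation error is then corrected as in Levinson's method of asymptotic integration.

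\begin{proof}[Proof of Theorem~\ref{finite}]
Choose an integer $\ell\ge2$ such that $|\beta|^\ell$ is integrable for all $\beta\in\W$. By \eqref{decay}, any $\ell>1/\alpha$ will do. So will $\ell=k_{\rm LZ}$, since $\ell_*\le k_{\rm LZ}+1$ \cite[Proposition 5.7]{Li}. Let $\beta$ be a nonzero element of $\W$ or an element of $\W_N$, and put $t=-s$. In both cases $\beta_s=F(\beta)+O(|\beta|^{N+1})$.

\emph{A tame approximation.} By Proposition~\ref{gradient}, $F=\nabla^{\mathfrak g}\En_c$. Replace $\mathfrak g$ and $\En_c$ by their Taylor polynomials of degree $N+1$. The Janet--Cartan theorem gives a local analytic isometric embedding $\iota$ of the resulting metric into a Euclidean space, with $\iota(0)=0$. Extend $-\En_c$ to be constant on the normal spaces, so that its Euclidean gradient along the image is the intrinsic gradient. Let $f$ be the Taylor polynomial of degree $N+1$ of the extension.

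Then $x=\iota(\beta)$ satisfies $|x'-\nabla f(x)|\le C|x|^{N+1}$, and $N+1\ge2\ell+1$. Theorem~\ref{tame} gives a tame curve $z$ with $|x-z|=O(|x|^{\ell+1})$. Each component of $x'$ is the sum of an integrable function and a function of $z$, which eventually has constant sign. Hence $|x'|$ and $|F(\beta)|$ are integrable.

\emph{The linearization.} We have $DF=\mathfrak g^{-1}D^2\En_c+O(|F|)$. So along $\beta$, the matrix $\mathfrak g^{1/2}DF\,\mathfrak g^{-1/2}$ is the sum of an integrable term and $H(z)$, for a symmetric polynomial matrix $H$. Choose a semialgebraic orthogonal matrix $O(z)$ that diagonalizes $H(z)$. Its time derivative is integrable by tameness, and so is that of $\mathfrak g^{1/2}(\beta)$. Also $(\log|x|)'$ equals $\langle\nabla f(z),z\rangle/|z|^2$ up to an integrable term.

Let $\hat F$ be either $F$ or $F^{[N]}$, and substitute
\[
 \xi=|x|^{-q}\,O(z)^{T}\mathfrak g^{1/2}(\beta)\,(\tilde\beta-\beta).
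\]
The equation $\tilde\beta_s=\hat F(\tilde\beta)$ becomes
\begin{equation}\label{lev}
 \xi_i'=d_i(t)\xi_i+R_i(t,\xi).
\end{equation}
The $d_i$ are semialgebraic functions of $z$. They eventually have constant sign, and they are the same for both choices of $\hat F$. On $|\xi|\le1$, both $R(t,0)$ and the Lipschitz constant of $R(t,\cdot)$ are integrable in $t$. Indeed, besides the terms already listed, truncation contributes $O(|x|^{N+1-q})$ and the nonlinearity contributes $O(|x|^q)$. The curve $\tilde\beta$ is $q$-close to $\beta$ exactly when $\xi\to0$.

\emph{The solutions tending to zero.} Let $\mathcal I$ be the set of $i$ with $\int^\infty d_i=-\infty$, and let $m=|\mathcal I|$. Put $U_i(t,u)=\exp\int_u^td_i$. For large $T$, the solutions of \eqref{lev} on $[T,\infty)$ with $|\xi|\le1$ and $\xi\to0$ are the solutions of
\begin{align*}
 \xi_i(t)&=U_i(t,T)\xi_i(T)+\int_T^tU_i(t,u)R_i(u,\xi(u))\,du&&(i\in\mathcal I),\\
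 \xi_i(t)&=-\int_t^\infty U_i(t,u)R_i(u,\xi(u))\,du&&(i\notin\mathcal I).
\end{align*}
The kernels are at most $1$ in the first line and at most $2$ in the second. So for $|\xi_{\mathcal I}(T)|<\frac12$ this is a contraction of the unit ball in the uniform norm. The fixed points depend continuously on $\xi_{\mathcal I}(T)$. They tend to zero uniformly in this parameter, by dominated convergence.

We obtain an open $m$-cell of germs for each large $T$. Along a rapidly increasing sequence of times $T$, these cells are nested and contain every germ with $\xi\to0$. Each is open in the next by invariance of domain. Their union, with the direct limit topology, is an open $m$-cell by Brown's theorem \cite{Br}.

Thus the trajectories of $F$ and of $F^{[N]}$ that are $q$-close to $\beta$ form nonempty cells of the same dimension. By Theorem~\ref{main}, slow solutions correspond to $(\W\setminus\{0\})\times E_+$. The difference $\Pi_Kh-\beta(h)$ is exponentially small, so these two curves are $q$-close by \eqref{rate}. Since $q$-closeness is an equivalence relation, (1) and (2) follow.

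\emph{The principal case.} By (L5) and (L6), $a_*/|a_*|$ is a critical point of $\En_{r+1}$ on the unit sphere, with critical value $|a_*|^{1-r}/(r^2-1)$. There are finitely many critical values, so $|a_*|$ is bounded in terms of the shrinker. If $\tilde\beta\ne\beta$ is a $q$-close trajectory of $F$, then eventually
\[
 |(\log|\tilde\beta-\beta|)_s|\le C|\beta|^{r-1}\le C_1/|s|,
\]
with $C_1$ depending only on the shrinker. So $|\tilde\beta-\beta|\ge c|s|^{-C_1}$, which is impossible when $q\ge(r-1)C_1$. This proves (3).
\end{proof}

\section{Complex projective tangent shrinkers}\label{sec:cp}
For $(\CP^{d-1},g_{\rm FS})$, equivariance determines the set $\W$ exactly. We use the following computations from \cite[Lemma 7.1 and Propositions 7.2, 7.3, and 7.8]{Li}. The space $E_+$ is $\R\Ric_{\bg}$, the space $K$ is equivariantly identified with the traceless Hermitian $d\times d$ matrices, and
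\[
 F_2(A)=\frac2{d+2}\Bigl(A^2-\frac{\tr A^2}dI\Bigr).
\]
A nonzero solution of $F_2(A)=A$ has one positive eigenvalue, of multiplicity $p<d/2$, and one negative eigenvalue. If $d=2n+2$ and $A_0=\operatorname{diag}(I_{n+1},-I_{n+1})$, then
\begin{equation}\label{cubic}
 F_3(A_0)=\gamma_nA_0,\qquad\gamma_n=\frac{4n}{(n+2)(2n+5)}>0 .
\end{equation}
The last formula rests on Li--Zhang \cite[Theorem 3.15]{LZ}.

\subsection{The unstable set}
Let $\mathcal R\subset K$ be the closed cone of matrices whose least eigenvalue has multiplicity at least $d/2$.

\begin{proposition}\label{cone}
Every element of $\W$ lies in $\mathcal R$. Conversely, every small nonzero $A\in\mathcal R$ lies on an element of $\W$, along which $|A|$ is strictly increasing.
\end{proposition}
\begin{proof}
Equivariance under the diagonal torus shows that $F$ preserves the diagonal matrices. So after a fixed conjugation a trajectory is diagonal, with entries $\lambda_i$. Equivariance under transpositions shows that the $i$th and $j$th entries of $F$ agree where $\lambda_i=\lambda_j$. Hence
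\begin{equation}\label{gaps}
 (\lambda_i-\lambda_j)_s=(\lambda_i-\lambda_j)\Bigl(\frac2{d+2}(\lambda_i+\lambda_j)+O(|A|^2)\Bigr).
\end{equation}
In particular the order and multiplicities of the eigenvalues are preserved, and $\mathcal R$ is invariant.

Let $A(s)$ be a nonzero element of $\W$. By (L6), its leading coefficient $a_*$ has one positive eigenvalue, of multiplicity $p\le d/2$, and one negative eigenvalue. The case $p=d/2$ is the nonprincipal case $F_2(a_*)=0$. For two of the $d-p$ negative eigenvalues of $A(s)$, the bracket in \eqref{gaps} is negative when $s\ll0$. Their distance is then nonincreasing in $s$ and tends to zero as $s\to-\infty$, so it vanishes. Thus the least eigenvalue has multiplicity exactly $d-p$.

For the converse, let $0\ne A\in\mathcal R$. Put $P=A-\lambda_{\min}(A)I$ and $m_j=\tr(P^j)/d$. Since $P\ge0$ has rank at most $d/2$, the Cauchy--Schwarz inequality gives $m_2\ge2m_1^2$ and $m_1m_3\ge m_2^2$. Therefore
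\[
 \frac{\tr A^3}d=m_3-3m_1m_2+2m_1^3\ge\frac{(m_2-m_1^2)(m_2-2m_1^2)}{m_1}\ge0 .
\]
If $\tr A^3=0$, then $m_2=2m_1^2$, so $d$ is even and $A$ is conjugate to a positive multiple of $A_0$. Now
\[
 \tr(AF(A))=\frac2{d+2}\tr A^3+\tr(AF_3(A))+O(|A|^5).
\]
By \eqref{cubic}, the second term is at least $c|A|^4$ in a conical neighborhood of the conjugates of $A_0$. On the rest of $\mathcal R$, the first term is at least $c|A|^3$. So $\tr(AF(A))\ge c|A|^4$ on $\mathcal R$ near zero. The backward trajectory therefore tends to zero.
\end{proof}

\subsection{The simplex and the nonprincipal solutions}
\begin{proof}[Proof of Theorem~\ref{cp}]
Since $E_+=\R\Ric_{\bg}$, Theorem~\ref{main} identifies $\A$ modulo time translation with $\W$. Fix a small $\delta$. By Proposition~\ref{cone}, each nonzero $A(\cdot)\in\W$ first reaches $|A|=\delta$ transversally, at a time $s_0$, and every point of $\mathcal R\cap\{|A|=\delta\}$ is reached in this way. Put
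\[
 P=e^{-s_0}\bigl(A(s_0)-\lambda_{\min}(A(s_0))I\bigr),
\]
and send the zero trajectory to $P=0$. This is the required equivariant homeomorphism, and $\operatorname{rank}P=p$. The other component of $G$ acts by complex conjugation, which preserves spectra. Hence
\[
 \mathscr M\cong\Bigl\{p_1\ge\dots\ge p_{\lfloor d/2\rfloor}\ge0,\ \sum p_i=1\Bigr\},
\]
which is a closed simplex.

Suppose that $p=n+1=d/2$. After conjugation, $A=xA_0+H$, where $x>0$ and $H=o(x)$ is a traceless diagonal matrix in the first block. We have $H=0$ exactly when $P$ is a multiple of a projection. Otherwise \eqref{gaps} gives
\begin{equation}\label{Hrate}
 (\log|H|)_s=\frac{2x}{n+2}(1+o(1)).
\end{equation}
As $\ell_*>3$, \eqref{rate} shows that $H$ decays faster than every power of $|s|$.

By equivariance and \eqref{cubic}, $F(xA_0)=\varphi(x)A_0$ with $\varphi(x)=\gamma_nx^3+O(x^4)$. So $x_s=\varphi(x)+O(|H|)$, and $x\sim(2\gamma_n|s|)^{-1/2}$. Integrating \eqref{Hrate} gives $\log|H|\sim-\sigma_n\sqrt{|s|}$, because
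\[
 \frac4{(n+2)\sqrt{2\gamma_n}}=\sigma_n .
\]
The reduced trajectory of $h_0$ is $x_0A_0$, where $(x_0)_s=\varphi(x_0)$. Integrating $x_s/\varphi(x)=1+O(|H|/x^3)$ gives a constant $c$ with
\[
 |x(s)-x_0(s+c)|\le\exp\bigl(-(\sigma_n+o(1))\sqrt{|s|}\bigr).
\]
Since $H\perp A_0$, the two reduced trajectories differ at the rate in \eqref{stretched}. The map $\Psi$ is bi-Lipschitz onto its image, and $h-\Psi(\beta(h))$ decays exponentially. This proves \eqref{stretched}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AS} D. Adams and L. Simon, Rates of asymptotic convergence near isolated singularities of geometric extrema, Indiana Univ. Math. J. 37 (1988).
\bibitem{Bamler} R. Bamler, Structure theory of non-collapsed limits of Ricci flows, arXiv:2009.03243.
\bibitem{Br} M. Brown, The monotone union of open $n$-cells is an open $n$-cell, Proc. Amer. Math. Soc. 12 (1961).
\bibitem{CMZ} P.-Y. Chan, Z. Ma, and Y. Zhang, On Ricci flows with closed and smooth tangent flows, Calc. Var. Partial Differential Equations (2024).
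\bibitem{CH} B. Choi and P.-K. Hung, Thom's gradient conjecture for nonlinear evolution equations, arXiv:2405.17510.
\bibitem{CL} K. Choi and Y. Lai, Convergence of Ricci flow and long-time existence of harmonic map heat flow, arXiv:2504.02804.
\bibitem{CM} K. Choi and C. Mantoulidis, Ancient gradient flows of elliptic functionals and Morse index, Amer. J. Math. 144 (2022).
\bibitem{DK} D. D'Acunto and K. Kurdyka, Bounds for gradient trajectories and geodesic diameter of real algebraic sets, Bull. London Math. Soc. 38 (2006).
\bibitem{vdD} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.
\bibitem{HI} M. Haragus and G. Iooss, \emph{Local Bifurcations, Center Manifolds, and Normal Forms in Infinite-Dimensional Dynamical Systems}, Springer, 2011.
\bibitem{Kr} K. Kr\"oncke, Stability and instability of Ricci solitons, Calc. Var. Partial Differential Equations 53 (2015).
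\bibitem{KMP} K. Kurdyka, T. Mostowski, and A. Parusi\'nski, Proof of the gradient conjecture of R. Thom, Ann. of Math. 152 (2000).
\bibitem{Li} Y. Li, Parametrization of ancient Ricci flows with smooth compact tangent shrinkers, arXiv:2610.30939.
\bibitem{LZ} Y. Li and W. Zhang, Rigidity of complex projective spaces in Ricci shrinkers, Calc. Var. Partial Differential Equations 62 (2023).
\bibitem{NV} N. Nguyen and G. Valette, Lipschitz stratifications in o-minimal structures, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem{NO1} \emph{Non-oscillation of real analytic gradient trajectories}, arXiv:2612.21513.
\bibitem{NO2} \emph{Non-oscillation of gradient trajectories for definable potentials}, arXiv:2612.33902.
\bibitem{NS} A. Nowel and Z. Szafraniec, On trajectories of analytic gradient vector fields, J. Differential Equations 184 (2002).
\bibitem{Palmer} K. J. Palmer, Linearization near an integral manifold, J. Math. Anal. Appl. 51 (1975).
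\bibitem{Perelman} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.
\bibitem{To} J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.
\bibitem{VI} A. Vanderbauwhede and G. Iooss, Center manifold theory in infinite dimensions, Dynamics Reported (N.S.) 1, Springer, 1992.
\end{thebibliography}
\end{document}
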